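# Separated nets in Lie groups and polycyclic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We answer Gromov's question on the bilipschitz equivalence of separated nets for all connected Lie groups. The nets of a noncompact connected Lie group fall into continuum many bilipschitz classes if the group is amenable, unimodular and not quasi-isometric to $\mathbb R$, and into a single class otherwise. In particular, every polycyclic group that is not virtually cyclic has a coarsely dense subset that is not bilipschitz equivalent to it.

## 1. Introduction

A *net* in a metric space is a uniformly separated, coarsely dense subset. Gromov [Gr, §1.A′] asked when two nets in the same space must be bilipschitz equivalent. For groups, with left-invariant Riemannian metrics or word metrics, the best previous results are the following.

- In a nonamenable space of bounded geometry, all nets are equivalent (Whyte [Wh]).
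- For $n\ge2$, $\mathbb R^n$ has inequivalent nets (Burago–Kleiner [BK], McMullen [Mc]), and in fact continuum many (Magazinov [Ma]).
- Every simply connected nilpotent Lie group of dimension at least 2 has inequivalent nets (Dymarz–Kelly–Li–Lukyanenko [DKLL]). In one such group they can be taken to be lattices (Burago [Bu]).
- In exponential growth, inequivalent nets were first found in lamplighter groups (Dymarz [Dy]). Dymarz and Navas [DN] then found them in SOL, in certain abelian-by-abelian groups and in the solvable Baumslag–Solitar groups.

The results in the last item rest on explicit descriptions of all quasi-isometries of the groups concerned. To my knowledge, the question has remained open for general Lie groups and polycyclic groups of exponential growth. We settle it.

**Theorem A.** *Let $G$ be a noncompact connected Lie group. If $G$ is amenable, unimodular and not quasi-isometric to $\mathbb R$, then its nets fall into $2^{\aleph_0}$ bilipschitz classes. Otherwise all its nets are bilipschitz equivalent.*

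**Theorem B.** *A virtually polycyclic group that is not virtually cyclic has $2^{\aleph_0}$ coarsely dense subsets, no two of which are bilipschitz equivalent.*

The main new content is the case of exponential growth. In polynomial growth we use [DKLL], together with a general dichotomy that turns two classes into continuum many. We do not settle the question for arbitrary finitely generated amenable groups.

**Method.** In outline, our argument resembles that of [Dy]: zoom in until a hypothetical bilipschitz bijection becomes linear, then compare cardinalities on Følner boxes. In [Dy] both steps use boundary maps, and the zooming is credited to Cooper and Souto. We carry out both steps without boundary maps.

First, we construct finitely many disjoint Følner sets, each with its own scale. Every Lipschitz function is nearly affine along a fixed flow on at least one of them (Section 4). The nesting is inspired by [BK, Mc] and by coarse differentiation [EFW]. Second, where a map has nearly affine abelianization, it is nearly determined by its values on an exponentially sparse set (Section 5). Consequently there are fewer such maps than there are ways to prescribe densities on Følner boxes (Section 6). The observation that a Lipschitz map carries little information on a sparse set also appears in Austin's work on orbit equivalence [Au].

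A recent preprint [OA] proves height rigidity for quasi-isometries of unimodular triangulable groups. We use neither that result nor any other quasi-isometric rigidity theorem.

## 2. A dichotomy and a reduction

By a *discrete space* we mean a uniformly discrete metric space that is quasi-isometric to an unbounded geodesic space, and in which balls of any given radius have uniformly bounded cardinality. A bijective quasi-isometry between discrete spaces is bilipschitz.

Let $Y$ be a discrete space with base point $y_0$. For a bounded function $\rho:Y\to\{1,2,\dots\}$, put
$$Y_\rho=\{(y,i):1\le i\le\rho(y)\},\qquad d((y,i),(y',i'))=d(y,y')+\mathbf 1_{i\ne i'}.$$
We identify $Y$ with $Y\times\{1\}$. For $S\subset Y$, let $Y_S=Y_{1+\mathbf 1_S}$ be the space obtained by doubling the points of $S$. Consider the following property.

> **(U)** There is $L$ such that for every $S\subset Y$ there is an $L$-bilipschitz bijection $f:Y_S\to Y$ with $d(f(y_0),y_0)\le L$.

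**Lemma 1.** *Either* (U) *holds, or the spaces $Y_S$ fall into $2^{\aleph_0}$ bilipschitz classes.*

*Proof.* For $L\in\mathbb N$, let $\mathcal E_L\subset 2^Y\times2^Y$ consist of the pairs $(S,S')$ that admit an $L$-bilipschitz bijection $Y_S\to Y_{S'}$ moving $y_0$ by at most $L$. A diagonal argument, applied to the maps and their inverses, shows that $\mathcal E_L$ is closed. If every $\mathcal E_L$ is nowhere dense, Mycielski's theorem [Ke, 19.1] gives a Cantor set of pairwise inequivalent $S$.

Otherwise there are $L$, $S'$ and a finite set $A$ such that $(S,S')\in\mathcal E_L$ for all $S$ having a certain prescribed intersection with $A$. By König's lemma, $Y$ contains an infinite injective sequence with bounded steps. Shifting along it gives, for every $S$, a bijection $Y_S\to Y_{S\setminus A}$ whose displacement is bounded independently of $S$. Hence all $Y_S$ are uniformly bilipschitz equivalent to $Y_{S'}$, with bounded displacement of $y_0$. Since $Y_\emptyset=Y$, (U) follows. ∎

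**Lemma 2.** *Let $M$ be a noncompact connected Lie group or an infinite finitely generated group. Suppose that two discrete spaces $Z_1,Z_2$ quasi-isometric to $M$ are not bilipschitz equivalent. Then the nets of $M$ fall into $2^{\aleph_0}$ classes.*

*Proof.* Choose a net $Y\subset M$ with large separation. Each $Y_S$ is then equivalent to a net of $M$: add a point at distance 1 from each point of $S$. Moreover, a quasi-isometry $Z_i\to M$ followed by a nearest-point map to $Y$ is surjective, with fibres of bounded size. So $Z_i$ is equivalent to some $Y_{\rho_i}$.

If $\max\rho=k>1$, then $Y_\rho$ is equivalent to a space obtained by doubling a subset of $Y_{\min(\rho,k-1)}$. By induction, (U) would make every $Y_\rho$ equivalent to $Y$. Hence (U) fails, and Lemma 1 applies. Nets are countable, so there are at most $2^{\aleph_0}$ of them. ∎

A *triangulable* group is a simply connected Lie group whose adjoint representation is upper triangular over $\mathbb R$ in some basis. Sections 3–6 prove the following.

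**Theorem 3.** *Let $G$ be triangulable, unimodular and not nilpotent, and let $Y\subset G$ be a net containing $y_0=1$. Then* (U) *fails.*

*Proof of Theorems A and B.* A connected Lie group is amenable and unimodular if and only if its nets admit Følner sequences, and this property is a quasi-isometry invariant [CH, §4.F]. When it fails, any quasi-isometry between two nets is at bounded distance from a bijection [Wh]. If $G$ is quasi-isometric to $\mathbb R$, listing a net in the order of its image in $\mathbb R$ gives a bilipschitz equivalence with $\mathbb Z$.

In the remaining case, $G$ is quasi-isometric to a triangulable group $G'$, as every connected Lie group is [Co, Lemma 6.7]. The group $G'$ is unimodular and has dimension at least 2. There are two inequivalent discrete spaces quasi-isometric to $G'$. This follows from [DKLL] if $G'$ is nilpotent, and from Theorem 3 and Lemma 1 otherwise. Lemma 2 gives Theorem A.

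A virtually polycyclic group is virtually a cocompact lattice in a simply connected solvable Lie group [Ra, Theorem 4.28]. That Lie group is amenable and unimodular. If the lattice is not virtually cyclic, the Lie group is noncompact and not quasi-isometric to $\mathbb R$. So Theorem B follows from Theorem A and Lemma 2. ∎

## 3. Følner boxes with thin boundary

From now on $G$ is as in Theorem 3. We write $|g|=d(1,g)$, $B(r)$ for the closed ball about $1$, $|A|$ for Haar measure, and $\operatorname{av}_A$ for the average over $A$. The letters $c,C$ denote positive constants that may change from line to line. In Sections 3 and 4 they depend only on $G$ and on the choices made in this section.

### Standard structure

Let $K$ be a simply connected nilpotent Lie group. Write $C^j\mathfrak k$ for the lower central series of its Lie algebra, and choose normed complements $C^j\mathfrak k=\mathfrak k_j\oplus C^{j+1}\mathfrak k$. Put
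$$Q_K(\rho)=\exp\Big\{\sum y_j: y_j\in\mathfrak k_j,\ \|y_j\|\le\rho^j\Big\}.$$
The volume of $Q_K(\rho)$ is a constant times a power of $\rho$. The Baker–Campbell–Hausdorff (BCH) formula and Guivarc'h's length estimate [Gu] give
$$Q_K(\rho)Q_K(m)\subset Q_K(\rho+Cm)\quad(\rho\ge m\ge1),\qquad 1+\Big|\exp\sum y_j\Big|_K\asymp1+\max_j\|y_j\|^{1/j}.\tag{1}$$

The exponential map of $G$ is a diffeomorphism [Di]. Let $\mathfrak h$ be a Cartan subalgebra, let $H=\exp\mathfrak h$, and let
$$\mathfrak g=\mathfrak h\oplus\bigoplus_{\alpha\ne0}\mathfrak g_\alpha$$
be the decomposition into generalized weight spaces. The group $H$ is nilpotent. The weights are real and extend to homomorphisms $G\to\mathbb R$.

The spaces $\mathfrak g_\alpha$ generate a nonzero nilpotent ideal $\mathfrak e$, which is the stable term of the lower central series of $\mathfrak g$. The group $E=\exp\mathfrak e$ is the exponential radical. By the theorem of Guivarc'h and Osin ([Os], [Co, §6]),
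$$|\exp y|\le C\log(2+\|y\|)\qquad(y\in\mathfrak e).\tag{2}$$
In particular, $ce^{cr}\le|B(r)|\le e^{Cr}$ for $r\ge1$.

Fix a unit vector $X\in\mathfrak h$ on which no nonzero weight vanishes, and put $a_t=\exp(tX)$. We also regard $X$ as a left-invariant vector field. Fix $d=\dim G/[G,G]$, and let $\mathcal L$ be the set of smooth 1-Lipschitz maps $G\to\mathbb R^d$.

**Lemma 4.** *For all large $\ell$ there are compact sets $D_\ell\subset G$, called boxes, with the following properties.*

**(a)** *$|D_\ell|\le e^{C\ell}$ and $D_\ell\subset B(\ell^C)$.*

**(b)** *For $1\le m\le c\ell$ there is a compact connected core $D_\ell^m\ni1$ with $D_\ell^mB(m)\subset D_\ell$ and $|D_\ell^m|\ge(1-Cm/\ell)|D_\ell|$.*

**(c)** *There are compactly supported probability densities $\nu^\pm$ with $\|\nu^\pm\|_\infty\le C\ell e^{-\sqrt\ell}/|D_\ell|$ such that, for all $u\in\mathcal L$,*
$$\Big|\operatorname{av}_{D_\ell}Xu-\frac{c_*}{\ell}\int u\,(\nu^+-\nu^-)\Big|\le C\ell^{-1/2}.$$
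*Here $c_*>0$ is a fixed constant.*

Part (c) is the property that Euclidean boxes lack. It says that a move of length $o(\ell)$ spreads the boundary over a volume much larger than that of the box.

*Proof.* **Construction.** Let $\mathfrak h_0\subset\mathfrak h$ be the common kernel of the weights, and let $N=\exp(\mathfrak e+\mathfrak h_0)$. Then $N/E$ is nilpotent and $G/N$ is abelian. A linear complement to $\mathfrak h_0\cap\mathfrak e$ in $\mathfrak h_0$ gives, by exponentiation, a section $\iota:N/E\to\exp\mathfrak h_0$.

Choose a complement $\mathfrak a=\mathfrak a'\oplus\mathbb RX$ to $\mathfrak h_0$ in $\mathfrak h$, and put $\sigma(\xi'+tX)=\exp(\xi')a_t$. Every element of $G$ is uniquely of the form
$$n\,\iota(y)\,\sigma(\xi),\qquad(n,y,\xi)\in E\times N/E\times\mathfrak a.$$
In these coordinates the product measure is a right Haar measure, and hence a Haar measure.

Let $\Phi$ be the set of weights on $\mathfrak e/[\mathfrak e,\mathfrak e]$. They are nonzero. Every weight on $C^j\mathfrak e/C^{j+1}\mathfrak e$ is a sum of $j$ of them, so $\Phi$ spans $\mathfrak a^*$. By unimodularity, some combination of all the elements of $\Phi$ with positive coefficients is zero. Hence
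$$\Pi=\{\xi\in\mathfrak a:\alpha(\xi)\le1\text{ for all }\alpha\in\Phi\}$$
is a compact convex neighbourhood of $0$. Let $k$ be the nilpotency class of $H$. Put $\rho=e^{\ell+\sqrt\ell}$ and
$$D_\ell(\lambda)=Q_E(\lambda\rho)\;\iota\big(Q_{N/E}(\lambda\ell^{k+2})\big)\;\sigma(\lambda\ell\Pi),\qquad D_\ell=D_\ell(1).$$
Part (a) follows from the product form of Haar measure and from (2).

**(b)** We claim that $D_\ell(\lambda)B(1)\subset D_\ell(\lambda+C/\ell)$ for $\frac12\le\lambda\le1$.

Take $x=nw\in D_\ell(\lambda)$, where $w=\iota(y)\sigma(\xi)$. Write $g\in B(1)$ as $n_0h$, with $n_0\in E$ and $h\in H$ bounded. By BCH in $H$,
$$\sigma(\xi)h=z\,\sigma(\xi+O(1)),\qquad z\in\exp\mathfrak h_0,\quad\|\log z\|\le C\ell^k.$$
So the image $\bar z$ of $z$ in $N/E$ lies in $Q_{N/E}(\ell^{k+1})$. Again by BCH, $\iota(y)z=n_1\iota(y\bar z)$ with $n_1\in E\cap H$ and $\|\log n_1\|\le\ell^C$. Thus
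$$xg=n\,(wn_0w^{-1})\,n_1\cdot\iota(y\bar z)\cdot\sigma(\xi+O(1)).$$

On a generalized weight space of weight $\alpha$, $\operatorname{Ad}(w)$ is $e^{\alpha(\xi)}$ times a polynomial in $\log w$. Its norm on $\mathfrak e/C^{j+1}\mathfrak e$ is therefore at most $\ell^Ce^{j\ell}$. Hence $wn_0w^{-1}$ and $n_1$ lie in $Q_E(\ell^Ce^\ell)\subset Q_E(\rho/\ell)$. The claim follows from (1). Now take $D_\ell^m=D_\ell(1-C\lceil m\rceil/\ell)$.

**(c)** Let $\Pi'$ be the projection of $\Pi$ to $\mathfrak a'$. For $\xi'\in\ell\Pi'$, let $\xi^-$ and $\xi^+$ be the initial and final points of the segment $\ell\Pi\cap(\xi'+\mathbb RX)$. Choose $n,y,\xi'$ independently and uniformly in $Q_E(\rho)$, $Q_{N/E}(\ell^{k+2})$ and $\ell\Pi'$. Put $x^\pm=n\,\iota(y)\sigma(\xi^\pm)$. Integration along the flow gives
$$\operatorname{av}_{D_\ell}Xu=\frac{c_*}{\ell}\,\mathbb E\,[u(x^+)-u(x^-)],\qquad c_*=|\Pi'|/|\Pi|.$$

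For each $\alpha\in\Phi$, choose $X_\alpha\in\mathfrak e$ whose image $\bar X_\alpha\in\mathfrak e/[\mathfrak e,\mathfrak e]\cong\mathfrak e_1$ is a unit eigenvector of weight $\alpha$. Order $\Phi$, and let $\alpha$ be the first weight with $\alpha(\xi^\pm)=\ell$. Choose $j\in\{1,\dots,\lceil e^{\sqrt\ell}\rceil\}$ and $t\in[0,1]$ uniformly and independently. Let $\nu^\pm$ be the law of
$$x^\pm\exp(3je^{\sqrt\ell}X_\alpha)\,a_t.$$
By (2), this point is within $C\sqrt\ell$ of $x^\pm$. This gives the error estimate.

The point has coordinates $(nn_j,\,y,\,\xi^\pm+tX)$, where $n_j\in E$ does not depend on $n$ and has image $3j\rho\bar X_\alpha$ in $\mathfrak e_1$. For fixed $y$ and $\xi'$, the sets $Q_E(\rho)n_j$ are therefore disjoint. So the density of $\nu^\pm$ is at most
$$\big(e^{\sqrt\ell}\,|Q_E(\rho)|\,|Q_{N/E}(\ell^{k+2})|\,|\ell\Pi'|\big)^{-1}=\frac{\ell e^{-\sqrt\ell}}{c_*|D_\ell|}.\qquad∎$$

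"Sufficiently large box" will mean $D_\ell$ with $\ell$ sufficiently large. By (b), large boxes $\Omega$ satisfy $|\Omega g\,\triangle\,\Omega|=o(|\Omega|)$, uniformly for $g$ in any fixed compact set.

## 4. Differentiation on disjoint Følner sets

For a probability measure $\theta$ on $G$, put $M_\theta\varphi(x)=\int\varphi(xy)\,d\theta(y)$. For $u\in\mathcal L$, put
$$\operatorname{dev}_ru(x)=\frac1{8r}\,\min_{A}\ \max_{|t|\le4r}|u(xa_t)-A(t)|\ \le1,$$
where $A$ ranges over the affine maps $\mathbb R\to\mathbb R^d$.

The first lemma says that deviation from affinity forces local averages of $Xu$ to exceed its global average in mean square. The proof is a quantitative form of the Mautner phenomenon; compare [Sh].

**Lemma 5.** *Let $\theta$ be a compactly supported probability measure, and let $\eta>0$. There are arbitrarily large $r$ such that, for all sufficiently large boxes $\Omega$ and all $u\in\mathcal L$,*
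$$|\operatorname{av}_\Omega Xu|^2+\operatorname{av}_\Omega(\operatorname{dev}_ru)^2\le\operatorname{av}_\Omega|M_\theta Xu|^2+\eta.$$

*Proof.* For $t\ne0$, put $\Delta_tu(x)=(u(xa_t)-u(x))/t$. Let $\mathfrak g^\pm$ be the sum of the $\mathfrak g_\alpha$ with $\pm\alpha(X)>0$. Let $K^\pm$ be the exponential of the union of the unit balls of $\mathfrak g^\pm$ and $\mathfrak h$. Since $G$ is connected, $\operatorname{supp}\theta\subset(K^+\cup K^-)^p$ for some $p$.

Uniformly for $y\in K^\pm$, we have $|a_{\mp t}ya_{\pm t}|=o(t)$ as $t\to+\infty$. On $\mathfrak g^\pm$ this holds by contraction. On $\mathfrak h$ it follows from (1), because the $j$-th coordinate of the conjugate is $O(t^{j-1})$. Thus, given $\gamma\in(0,1)$, there is $t_0$ such that
$$|\Delta_{\pm t}u(xy)-\Delta_{\pm t}u(x)|\le\gamma\qquad(t\ge t_0,\ y\in K^\pm,\ x\in G,\ u\in\mathcal L).\tag{3}$$

Let $U_y$ be right translation on $L^2(G;\mathbb C^d)$, which is unitary. Put
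$$v=|\Omega|^{-1/2}\mathbf 1_\Omega\,Xu,\qquad A_t=\frac1t\int_0^tU_{a_\tau}\,d\tau.$$
Then $\|v\|\le1$. For large $\Omega$, bounded translations can be moved past the cutoff $\mathbf 1_\Omega$ with error $o(1)$ in norm, uniformly in $u$.

Let $\omega\in\mathbb R$ be the spectral variable of the group $(U_{a_\tau})$. The operator $A_t$ has multiplier $m(t\omega)$, where $m(z)=(e^{iz}-1)/(iz)$ satisfies $|m(z)-1|\le|z|$ and $|m(z)|\le\min(1,2/|z|)$.

Put $t_j=t_0\gamma^{-2j}$ for $1\le j\le\lceil\gamma^{-2}\rceil$. The bands $\{\gamma\le t_j|\omega|<1/\gamma\}$ are disjoint. So for some $t=t_j$, the component of $v$ in the corresponding band has norm at most $\gamma$. Let $v_0$ be the component of $v$ in $\{t|\omega|<\gamma\}$. For any fixed $s\ge\max_jt_j$,
$$\|A_{\pm t}v-v_0\|\le4\gamma,\qquad\|A_sv\|\le\|v_0\|+3\gamma.$$

By (3), for large $\Omega$ we get $\|U_yv_0-v_0\|\le10\gamma$ on $K^+\cup K^-$. Hence $\|U_yv_0-v_0\|\le10p\gamma$ on $\operatorname{supp}\theta$. Integrating the identity $\|v_0\|^2=\langle U_yv,U_yv_0\rangle$ against $\theta$ gives
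$$\|v_0\|^2\le\|M_\theta v\|\,\|v_0\|+10p\gamma,$$
so $\|v_0\|^2\le\|M_\theta v\|^2+20p\gamma$. Therefore
$$\operatorname{av}_\Omega|\Delta_su|^2\le\operatorname{av}_\Omega|M_\theta Xu|^2+(20p+15)\gamma+o(1).\tag{4}$$

Now let $8r=Js$ with $J\in\mathbb N$. Put $d_j(x)=\Delta_su(xa_{-4r+js})$ for $0\le j<J$, and let $\bar d$ be their mean. Comparing $t\mapsto u(xa_t)$ with its chord over $[-4r,4r]$ gives
$$\operatorname{dev}_ru\le\Big(\frac1J\sum_j|d_j-\bar d|^2\Big)^{1/2}+\frac2J,\qquad\text{so}\qquad(\operatorname{dev}_ru)^2+|\bar d|^2\le\frac1J\sum_j|d_j|^2+\frac8J.$$
Average this over $\Omega$. We have
$$\operatorname{av}_\Omega|d_j|^2=\operatorname{av}_\Omega|\Delta_su|^2+o(1),\qquad \operatorname{av}_\Omega|\bar d|^2\ge|\operatorname{av}_\Omega Xu|^2-o(1).$$
With $\gamma$ small and $J$ large, (4) finishes the proof. ∎

The next lemma says that a sparse family of boxes detects these local averages, simultaneously for all $u$.

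**Lemma 6.** *Let $\tau,\eta\in(0,1)$. For every sufficiently large box $D$ there is a compactly supported probability measure $\theta$ such that every sufficiently large box $\Omega$ contains translates $g_1D,\dots,g_nD$ with:*

1. *$\tau|\Omega|/2\le n|D|\le\tau|\Omega|$;*
2. *$\sum_{i\ne j}|g_iD\cap g_jD|\le8\tau n|D|$;*
3. *$\operatorname{av}_\Omega|M_\theta Xu|^2\le\frac1n\sum_j|\operatorname{av}_{g_jD}Xu|^2+\eta$ for all $u\in\mathcal L$.*

*Proof.* Let $D=D_\ell$, with densities $\nu^\pm$ as in Lemma 4(c). Let $\kappa_k$ be the uniform probability on $B(k)$. Put $\nu_k^\pm=\nu^\pm*\kappa_1*\dots*\kappa_k$ for $k\ge0$. Then
$$\beta_k:=|D|\max_\pm\|\nu_k^\pm\|_\infty\le\min\big(C\ell e^{-\sqrt\ell},\,e^{C\ell-ck}\big).$$
Hence $\sum_{k\ge0}(k+1)\beta_k^{1/2}\le C$, independently of $\ell$.

For a large integer $K$, let $F^+=D_{K^3}$, and let $F$ be its core of depth $2K^2$. Put $\varrho=\max_{x\in F^+}|x|$. By Lemma 4(a,b), we can fix $K$ so that
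$$|F^+|\le2|F|,\qquad F\cdot\operatorname{supp}\nu_k^\pm\subset F^+\ \ (k\le K),\qquad\varrho\,\beta_K^{1/2}\le1.$$
Let $\theta$ be the convolution of the uniform probabilities on $F$ and on $D$. Put $b(g)=\operatorname{av}_{gD}Xu$ and $q=M_\theta Xu$. Then $q(x)=\operatorname{av}_{xF}b$.

The sets $\Omega'=\{g:gD\subset\Omega\}$ and $\Omega''=\{x:xF\subset\Omega'\}$ lie in $\Omega$ and have measure $(1-o(1))|\Omega|$. Let $n=\lfloor\tau|\Omega|/|D|\rfloor$, so that item 1 holds. Choose $g_1,\dots,g_n$ independently and uniformly in $\Omega'$. For $i\ne j$ we have $\mathbb E|g_iD\cap g_jD|\le|D|^2/|\Omega'|$. So item 2 holds with probability at least $3/4$.

For $x\in\Omega''$, define the random measures
$$\mu_x=\frac{|\Omega'|}{n|F|}\sum_{j:\,g_j\in xF}\delta_{g_j},\qquad\zeta_x=\mu_x-\mathbb E\mu_x.$$
Here $\mathbb E\mu_x$ is the uniform probability on $xF$. By independence,
$$\mathbb E\|\zeta_x*\nu_k^\pm\|_2^2\le\frac{|\Omega'|}{n|F|}\|\nu_k^\pm\|_2^2\le\frac{2\beta_k}{\tau|F|}.$$
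For $k\le K$, the function $\zeta_x*\nu^\pm_k$ is supported in $xF^+$. Hence
$$\mathbb E\|\zeta_x*\nu_k^\pm\|_1\le2(\beta_k/\tau)^{1/2}.\tag{5}$$

For every $u\in\mathcal L$, telescoping in $k$ gives
$$\Big|\int(u-u(x))\,(\zeta_x*\nu^\pm)\Big|\le\sum_{k<K}(k+1)\|\zeta_x*\nu_k^\pm\|_1+\varrho\,\|\zeta_x*\nu_K^\pm\|_1.$$
The right side does not depend on $u$. By (5), its expectation is at most $C\tau^{-1/2}$. Also $\mathbb E\|\zeta_x\|\le2$ in total variation, and $|\zeta_x(G)|\le\|\zeta_x*\nu^+\|_1$.

Apply Lemma 4(c) to the functions $y\mapsto u(gy)-u(x)$, and integrate in $g$ against $\zeta_x$. We obtain a random variable $Z(x)$, not depending on $u$, with
$$\Big|\int b\,d\zeta_x\Big|+|\zeta_x(G)|\le Z(x),\qquad\mathbb EZ(x)\le C(\tau\ell)^{-1/2}.$$
Since $|b|^2\ge2\langle b,q(x)\rangle-|q(x)|^2$ and $|q|\le1$, it follows that
$$\int|b|^2d\mu_x\ge|q(x)|^2-2Z(x).$$
Integrate over $x\in\Omega''$, using $|\{x:g_j\in xF\}|=|F|$:
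$$\frac{|\Omega'|}{n}\sum_j|b(g_j)|^2\ge\int_{\Omega''}\big(|q|^2-2Z\big).$$
With probability at least $1/2$ we have $\operatorname{av}_{\Omega''}Z\le2C(\tau\ell)^{-1/2}$. For large $\ell$ and large $\Omega$, this gives item 3 for all $u$ at once. So items 1–3 hold together with positive probability. ∎

**Proposition 7.** *For every integer $k\ge0$ and every $\eta\in(0,1)$ there is $\delta\in(0,1]$ with the following property. For every $r_0$ there are $r_1,\dots,r_k\ge r_0$ such that every sufficiently large box $\Omega$ contains disjoint measurable sets $R_1,\dots,R_k$ satisfying:*

1. *$|R_i|\ge\delta|\Omega|$;*
2. *$|R_ig\,\triangle\,R_i|\le\eta|R_i|$ whenever $|g|\le e^{r_i}$;*
3. *$|\operatorname{av}_\Omega Xu|^2+\sum_{i}\operatorname{av}_{R_i}(\operatorname{dev}_{r_i}u)^2\le1+\eta$ for all $u\in\mathcal L$.*

It will matter that $\delta$ does not depend on $r_0$.

*Proof.* The case $k=0$ is trivial. To pass from $k$ to $k+1$, apply the case $k$ with $\eta'=\eta/(100(k+1))$. This gives $\delta'$ and $r_1,\dots,r_k$. Put $\tau=\eta'\delta'$.

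Fix a box $D$ large enough that it contains sets $R_1',\dots,R_k'$ as in the statement, and that Lemma 6 applies with $(\tau,\eta')$. Let $\theta$ be the resulting measure. Let $r_{k+1}\ge r_0$ be given by Lemma 5 for $(\theta,\eta')$. For large $\Omega$, take $g_1,\dots,g_n$ from Lemma 6.

Combine Lemma 5, Lemma 6, and the inductive hypothesis for the functions $u(g_j\,\cdot)$:
$$|\operatorname{av}_\Omega Xu|^2+\operatorname{av}_\Omega(\operatorname{dev}_{r_{k+1}}u)^2+\sum_{i\le k}\frac1n\sum_j\operatorname{av}_{g_jR_i'}(\operatorname{dev}_{r_i}u)^2\le1+3\eta'.\tag{6}$$

Let $O$ be the set of points that lie in $g_jD$ for at least two indices $j$. For each $i\le k$,
$$\sum_j|g_jD\cap O|\le8\tau n|D|\le8\eta'n|R_i'|.$$
Put
$$R_i=\bigcup_jg_jR_i'\setminus O\quad(i\le k),\qquad R_{k+1}=\Omega\setminus\bigcup_jg_jD.$$
These sets are disjoint, and item 1 holds with $\delta=\tau\delta'/4$.

For $i\le k$, the uniform density on $R_i$ is within $16\eta'$ in $L^1$ of the mean of the uniform densities on the sets $g_jR_i'$. The uniform density on $R_{k+1}$ is within $2\eta'$ of that on $\Omega$. Item 2 therefore follows from the inductive hypothesis and the Følner property of $\Omega$. Item 3 follows from (6). ∎

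## 5. Recovering a map from a sparse sample

Fix a net $Y\ni1$ and $L\ge1$. From now on, constants may also depend on $Y$ and $L$.

Partition $G$ into Borel Voronoi cells $V_y$, $y\in Y$, with $yB(c)\subset V_y\subset yB(C)$. Write $[x]=y$ for $x\in V_y$. We extend each $L$-Lipschitz map $f:Y\to G$ to $G$ by $f(x)=f([x])$.

Let $\pi:G\to G/[G,G]=\mathbb R^d$ be the projection. Fix a smooth compactly supported probability density $\psi$, and put
$$u_f(x)=\int\pi f(z)\,\psi(x^{-1}z)\,dz.$$
Then $|u_f-\pi f|\le C$, and $u_f/C\in\mathcal L$.

Let $\varepsilon$ be the reciprocal of a large integer, and let $r$ be large in terms of $\varepsilon$. Call $x$ *straight for $f$* (at scale $r$) if some affine map $A$ satisfies
$$|u_f(xa_t)-A(t)|\le\varepsilon r\qquad(|t|\le4r).$$

### A normal series

Since $G$ is triangulable, its lower central series refines to a series of closed connected normal subgroups
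$$G=G_0\supset G_1=[G,G]\supset G_2\supset\dots\supset G_n=\{1\}$$
that passes through $E$ and has $G_i/G_{i+1}\cong\mathbb R$ for $i\ge1$. Give each $G/G_i$ the quotient metric.

Fix $i\ge1$, and let $V=G_i/G_{i+1}$. The group $G$ acts on $V$ by multiplication by $e^{\beta}$, where $\beta:G\to\mathbb R$ is a homomorphism. For $v\in V$, write $\|v\|$ for its absolute value as a real number and $|v|$ for its length in $G/G_{i+1}$. One of the following holds:

- **(E)** $1+|v|\asymp\log(2+\|v\|)$.
- **(P)** $\beta=0$, and $1+|v|\asymp(1+\|v\|)^{1/j}$ for some $j\ge2$.

Indeed, if $G_{i+1}\supset E$, then $G/G_{i+1}$ is nilpotent and nonabelian, and $V$ lies in the last nontrivial term of its lower central series. So (1) gives (P). Otherwise $G_i\subset E$, and (2) gives the upper bound in (E). For the lower bound, integrate a faithful linear representation of the Lie algebra of $G/G_{i+1}$. By Lie's theorem, $V$ acts by a nontrivial unipotent one-parameter group, whose norm grows at least linearly in $\|v\|$. Matrix norms grow at most exponentially in $|v|$, which gives the bound.

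### The random sample

By unimodularity, there are $\lambda>0$ and $X_+\ne0$ with $[X,X_+]=\lambda X_+$. Put $b_j=\exp(jX_+)$. Scale $X_+$ so that, for every $x$, the points $[xb_j]$, $j\in\mathbb Z$, are distinct. Put $M=\lfloor e^{\lambda r}\rfloor$. Then
$$d(xb_ja_t,\,xa_t)=|\exp(je^{-\lambda t}X_+)|\le C\qquad(1\le j\le M,\ t\ge r).\tag{7}$$
In particular, $|b_j|\le2r+C$ for these $j$.

Choose independent uniform labels $\omega_i(y)\in[0,1]$, for $0\le i<n$ and $y\in Y$. Put
$$P=\{y\in Y:\omega_i(y)\le M^{-1/2}\text{ for some }i\}.$$
For $x\in G$, let $p_i^\pm(x)$ be the point among $xa_{\pm r}b_1,\dots,xa_{\pm r}b_M$ that minimizes $\omega_i([\,\cdot\,])$. Let
$$\mathcal T_i(x)=\{xa_t,\ p_i^+(x)a_t,\ p_i^-(x)a_t\ :\ t\in\varepsilon r\mathbb Z,\ |t|\le2r\}\subset xB(6r).$$
None of these objects depends on $f$.

Define sets $W_i(f)$ recursively, starting from $W_0(f)=G$. A point $x$ belongs to $W_{i+1}(f)$ if:

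- $x$, $p_i^+(x)$ and $p_i^-(x)$ are straight for $f$;
- $[p_i^+(x)]$ and $[p_i^-(x)]$ lie in $P$;
- $\mathcal T_i(x)\subset W_i(f)$.

**Lemma 8.** *Fix $f$. Let $R$ be a set of finite measure with $|Rg\,\triangle\,R|\le\eta|R|$ for $|g|\le6nr$. Suppose that the points of $R$ that are not straight for $f$ have measure at most $\eta|R|$. Then*
$$\mathbb E\,|R\setminus W_n(f)|\le(C/\varepsilon)^n\big(\eta+e^{-\sqrt M}\big)|R|.$$

*Proof.* Let $\chi$ be the indicator of the points that are not straight, and put $\varphi_i(x)=\mathbb P(x\notin W_i(f))$.

By symmetry, the index $j$ defining $p_i^\pm(x)$ is uniform in $\{1,\dots,M\}$. It is independent of $W_i(f)$, which depends only on $\omega_0,\dots,\omega_{i-1}$. The probability that $[p_i^\pm(x)]\notin P$ is at most $(1-M^{-1/2})^M\le e^{-\sqrt M}$. Hence
$$\varphi_{i+1}\le2e^{-\sqrt M}+3M_\theta\chi+(C/\varepsilon)M_{\theta'}\varphi_i$$
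for some probability measures $\theta,\theta'$ on $B(6r)$.

Iterate this from $\varphi_0=0$, and use $\int_R\chi(xg)\,dx\le2\eta|R|$ for $|g|\le6nr$. ∎

**Lemma 9.** *Let $f,f':Y\to G$ be $L$-Lipschitz, and let $x\in W_n(f)\cap W_n(f')$. If $f=f'$ on $P\cap xB(6nr)$, then*
$$d(f(x),f'(x))\le C\varepsilon^{c}r,$$
*where $c$ and $C$ do not depend on $\varepsilon$ or $r$.*

*Proof.* Put $\varepsilon_1=C\varepsilon$ and $\varepsilon_{i+1}=C\varepsilon_i^{1/2}$, with suitably large constants. Since $\varepsilon$ is small, $\varepsilon\le\varepsilon_i\le1$. We prove the following by induction on $i\ge1$:

> If $x\in W_i(f)\cap W_i(f')$ and $f=f'$ on $P\cap xB(6ir)$, then $f(x)$ and $f'(x)$ are within $\varepsilon_ir$ in $G/G_i$.

First suppose that $x$ and $p^\pm=p_i^\pm(x)$ are straight for $f$. Let $A$ be an affine approximation at $x$. By (7), an affine approximation at $p^\pm$ is within $C\varepsilon r$ of $A(t\pm r)$ for $r\le t\le3r$. Both maps are affine, so the same holds on $[-4r,4r]$ with a larger constant. Thus
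$$|\pi f(xa_t)-A(t)|\le C\varepsilon r,\qquad|\pi f(p^\pm a_t)-A(t\pm r)|\le C\varepsilon r\qquad(|t|\le4r).\tag{8}$$

*The case $i=1$.* By (8),
$$\pi f(x)=\tfrac12\big(\pi f(p_0^+(x))+\pi f(p_0^-(x))\big)+O(\varepsilon r).$$
The same holds for $f'$, and the two maps agree at $p_0^\pm(x)$.

*The step from $i$ to $i+1$.* Let $V$ and $\beta$ be as above. We also regard $\beta$ as a linear form on $\mathbb R^d$. If $\beta(A(t))$ is nonincreasing in $t$, consider the chain
$$x,\ xa_{\varepsilon r},\ \dots,\ xa_{2r},\ p^+a_r,\ p^+a_{r-\varepsilon r},\ \dots,\ p^+.$$
Otherwise, consider the chain
$$x,\ p^-a_r,\ p^-a_{r-\varepsilon r},\ \dots,\ p^-.$$
The chain lies in $\mathcal T_i(x)$. By (7), its steps have length at most $\varepsilon r$. By (8), every point $z$ of the chain satisfies
$$\beta(f(z))\le\beta(f(x))+C\varepsilon r.\tag{9}$$
Pass to a subchain $x=x_0,\dots,x_k$ with the same endpoints, with steps at most $\varepsilon_ir$, and with $k\le C/\varepsilon_i$.

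Let $F_j$ and $F_j'$ be the images of $f(x_j)$ and $f'(x_j)$ in $G/G_{i+1}$. By the inductive hypothesis,
$$F_j'=v_jF_jw_j,\qquad v_j\in V,\quad|w_j|\le\varepsilon_ir.$$
Since $[x_k]\in P$, we can take $v_k$ and $w_k$ trivial. Put $z_j=F_j^{-1}v_j^{-1}v_{j+1}F_j\in V$. The identity
$$F_j'^{-1}F_{j+1}'=w_j^{-1}\,z_j\,(F_j^{-1}F_{j+1})\,w_{j+1}$$
shows that $|z_j|\le C\varepsilon_ir$.

In additive notation on $V$, the element $z=F_0^{-1}v_0F_0$ is
$$z=-\sum_{j<k}e^{\beta(F_j)-\beta(F_0)}z_j.$$
In case (E), inequality (9) gives $|z|\le C(1+\log k+\varepsilon r+\varepsilon_ir)\le C\varepsilon_ir$. In case (P), we get $|z|\le Ck^{1/2}\varepsilon_ir\le C\varepsilon_i^{1/2}r$. Since $F_0^{-1}F_0'=zw_0$, the induction is complete. ∎

## 6. Counting: proof of Theorem 3

Suppose that (U) holds with constant $L$. We apply Section 5 to the restrictions to $Y$ of the maps in (U).

### Parameters

We choose the parameters in the following order.

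1. Choose $\gamma>0$ small in terms of $G$ and $Y$, as required in Step 2 below. Let $c_0>0$ be the constant of Step 3, which depends only on $G$.
2. For a scale $r$, put $m=C'\varepsilon^cr$, with $c$ from Lemma 9 and $C'$ a large constant. Let $T=T(r)$ be the box $D_\ell$ with $\ell=Cm/\gamma$, so that $|T^m|\ge(1-\gamma)|T|$. By Lemma 4(a), we can fix $\varepsilon$ so small that, for all large $r$,
$$|T|\le e^{c_0r/2},\qquad T\subset B(e^r).\tag{10}$$
3. Choose $\eta\le\gamma/2$ so small that, for large $r$, the bound in Lemma 8 is at most $\gamma^2|R|/2000$.
4. Choose $k$ large in terms of $\varepsilon$ and $\eta$, and take $\delta$ from Proposition 7.
5. Choose $r_0$ large in terms of all the above, and take $r_1,\dots,r_k$ from Proposition 7. Finally, take a sufficiently large box $\Omega$, with its sets $R_1,\dots,R_k$.

For every $L$-Lipschitz $f:Y\to G$, Proposition 7 gives an index $i$ with
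$$\operatorname{av}_{R_i}\big(\operatorname{dev}_{r_i}(u_f/C)\big)^2\le2/k.$$
The proportion of points of $R_i$ that are not straight at scale $r_i$ is then at most $C/(k\varepsilon^2)$. By the choice of $k$, this is at most $\eta$. When the proportion is at most $\eta$, we say that $f$ is *straight on $R_i$*. Thus every $f$ is straight on some $R_i$.

### Cells and patterns

Fix $i$, and write $R=R_i$, $r=r_i$ and $T=T(r_i)$. Choose a maximal family of disjoint measurable sets $U_1,\dots,U_K\subset R$ such that each $U_j$ lies in a translate $g_jT$ and has $|U_j|\ge(1-\gamma)|T|$. Let $U$ be their union.

By maximality, $|gT\cap(R\setminus U)|<(1-\gamma)|T|$ for every $g$. Integrating over $g\in R$ gives
$$(1-\gamma)|T||R|\ge\int_T|Rt\cap(R\setminus U)|\,dt\ge|T|\big((1-\eta)|R|-|U|\big).$$
Hence $|U|\ge\gamma|R|/2$. By (10),
$$K\ge\frac{\gamma|R|}{2|T|}\ge\tfrac12\gamma\delta\,|\Omega|\,e^{-c_0r/2}.\tag{11}$$

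Let $Y^j$ be the set of $y\in Y$ with $|V_y\cap U_j|>|V_y|/2$. These sets are pairwise disjoint, over all $j$ and all levels $i$.

A *pattern* at level $i$ is an element $w\in\{0,1\}^K$. A set $S\subset Y$ *follows* $w$ if $Y^j\subset S$ whenever $w_j=1$, and $Y^j\cap S=\emptyset$ whenever $w_j=0$. The pattern is *realizable* if, for some $S$ following it, there is a bijection $f:Y_S\to Y$ as in (U) that is straight on $R_i$.

**Claim.** *At each level, some pattern is not realizable.*

The claim proves the theorem. Choose a non-realizable pattern at each level. By disjointness, a single set $S$ follows all of them. The bijection $Y_S\to Y$ given by (U) is straight on some $R_i$, which is a contradiction.

### Proof of the claim

Suppose that every $w\in\{0,1\}^K$ is realizable, and fix realizations $f_w:Y_{S_w}\to Y$.

**Step 1: a common sample.** Let $\Omega'$ be the core of $\Omega$ of depth $r^2$. Put
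$$P'=P\cap\Omega'B(6nr),\qquad\mathcal B_w=R\setminus\big(\Omega'\cap W_n(f_w)\big).$$
The Voronoi cells of the points of $Y\cap\Omega'B(6nr)$ lie in $\Omega$. Hence $\mathbb E\,\#P'\le C|\Omega|M^{-1/2}$. By Lemma 8, and because $|R|\ge\delta|\Omega|$ with $\Omega$ large, we have $\mathbb E|\mathcal B_w|\le\gamma^2|R|/1000$ for each $w$.

Apply Markov's inequality to $\#P'$ and to the mean of $|\mathcal B_w|$ over $w$. We can then fix the labels so that $\#P'\le C|\Omega|M^{-1/2}$ and at least half of the patterns satisfy
$$|\mathcal B_w|\le\gamma^2|R|/100.$$
Call these patterns *good*.

**Step 2: the sample nearly determines the pattern.** Let $w,w'$ be good, with $f_w=f_{w'}$ on $P'$. We show that they differ in at most $K/25$ places.

Put $\mathcal B=\mathcal B_w\cup\mathcal B_{w'}$. By (11), at most $\gamma|R|/(50|T|)\le K/25$ indices $j$ have $|U_j\cap\mathcal B|>\gamma|T|$. Take any other $j$, and suppose that $w_j=1$ and $w_j'=0$. Put
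$$U^*=(U_j\cap g_jT^m)\setminus\mathcal B,\qquad A=\{y\in Y^j:V_y\cap U^*\ne\emptyset\},\qquad A^+=\{y\in Y:V_y\subset g_jT\}.$$
Then $A\subset A^+$ and $|g_jT\setminus U^*|\le3\gamma|T|$. The cells of $A^+$ cover $g_jT^m$. Each cell of $A^+\setminus A$ has at least half of its measure in $g_jT\setminus U^*$. Hence
$$\#A^+\ge c|T|,\qquad\#(A^+\setminus A)\le C\gamma|T|,\tag{12}$$
with constants depending only on $G$ and $Y$.

Let $y\in A$ and $x\in V_y\cap U^*$. By Lemma 9, $d(f_w(y),f_{w'}(y))\le C\varepsilon^cr$. So the injection $f_{w'}^{-1}f_w$ sends each of the two points of $Y_{S_w}$ over $y$ to within $L(L+C\varepsilon^cr)$ of $y$. For $C'$ large, the images lie over points $y'$ with $V_{y'}\subset xB(m)\subset g_jT$. That is, they lie over $A^+$.

The space $Y_{S_{w'}}$ has one point over each element of $A$, and at most two over any other element of $Y$. Therefore
$$2\,\#A\le\#A+2\,\#(A^+\setminus A).$$
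This gives $\#A^+\le3\,\#(A^+\setminus A)$, which contradicts (12) for small $\gamma$. By symmetry, $w_j=w_j'$.

**Step 3: there are few restrictions to the sample.** Let $Q\ni1$ be a maximal $r$-separated subset of $\Omega'$. The balls of radius $r/3$ about its points are disjoint and lie in $\Omega$. By exponential growth, $\#Q\le C|\Omega|e^{-cr}$.

Since $\Omega'$ is connected, $Q\cup P'$ can be listed, starting with $1$, so that each later point is within $Cr$ of an earlier one. There are at most $C$ possibilities for $f_w(1)$. Given the earlier values, each later value lies in $Y$ and in a known ball of radius $Cr$. This leaves at most $e^{Cr}$ possibilities for it.

The number of possible restrictions $f_w|_{P'}$ is therefore at most
$$\exp\big(Cr(\#Q+\#P')\big)\le\exp\big(|\Omega|e^{-c_0r}\big)$$
for large $r$, where $c_0>0$ depends only on $\lambda$ and the growth rate of $G$. Recall that $r_0$ was chosen after $\gamma$ and $\delta$. By (11), the number of restrictions is thus at most $2^{K/10}$.

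**Conclusion.** By Step 2, each restriction comes from at most
$$\sum_{j\le K/25}\binom Kj\le2^{K/2}$$
good patterns. There are at least $2^{K-1}$ good patterns, so $2^{K-1}\le2^{K/10+K/2}$. This is false, because $K\ge3$ for large $\Omega$. The claim follows, and with it Theorem 3 and Theorems A and B. ∎

## References

[Au] T. Austin, *Behaviour of entropy under bounded and integrable orbit equivalence*, Geom. Funct. Anal. 26 (2016).

[Bu] D. Burago, *Quasi-isometric lattices that are not bi-Lipschitz equivalent*, arXiv:2611.39122.

[BK] D. Burago and B. Kleiner, *Separated nets in Euclidean space and Jacobians of biLipschitz maps*, Geom. Funct. Anal. 8 (1998).

[Co] Y. de Cornulier, *Dimension of asymptotic cones of Lie groups*, J. Topol. 1 (2008).

[CH] Y. Cornulier and P. de la Harpe, *Metric Geometry of Locally Compact Groups*, EMS, 2016.

[Di] J. Dixmier, *L'application exponentielle dans les groupes de Lie résolubles*, Bull. Soc. Math. France 85 (1957).

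[Dy] T. Dymarz, *Bilipschitz equivalence is not equivalent to quasi-isometric equivalence for finitely generated groups*, Duke Math. J. 154 (2010).

[DKLL] T. Dymarz, M. Kelly, S. Li and A. Lukyanenko, *Separated nets in nilpotent groups*, Indiana Univ. Math. J. 67 (2018); arXiv:1608.08572.

[DN] T. Dymarz and A. Navas, *Non-rectifiable Delone sets in SOL and other solvable groups*, Indiana Univ. Math. J. 67 (2018); arXiv:1508.03218.

[EFW] A. Eskin, D. Fisher and K. Whyte, *Coarse differentiation of quasi-isometries I, II*, Ann. of Math. 176 (2012) and 177 (2013).

[Gr] M. Gromov, *Asymptotic invariants of infinite groups*, LMS Lecture Note Ser. 182, 1993.

[Gu] Y. Guivarc'h, *Croissance polynomiale et périodes des fonctions harmoniques*, Bull. Soc. Math. France 101 (1973).

[Ke] A. Kechris, *Classical Descriptive Set Theory*, Springer, 1995.

[Ma] A. Magazinov, *The family of bi-Lipschitz classes of Delone sets in Euclidean space has the cardinality of the continuum*, Proc. Steklov Inst. Math. 275 (2011).

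[Mc] C. McMullen, *Lipschitz maps and nets in Euclidean space*, Geom. Funct. Anal. 8 (1998).

[OA] OpenAI, *Quasi-isometric recognition of virtually polycyclic groups*, preprint, 2026, github.com/openai/math.

[Os] D. Osin, *Exponential radicals of solvable Lie groups*, J. Algebra 248 (2002).

[Ra] M. S. Raghunathan, *Discrete Subgroups of Lie Groups*, Springer, 1972.

[Sh] Y. Shalom, *Harmonic analysis, cohomology, and the large-scale geometry of amenable groups*, Acta Math. 192 (2004).

[Wh] K. Whyte, *Amenability, bi-Lipschitz equivalence, and the von Neumann conjecture*, Duke Math. J. 99 (1999).
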